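\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{ass}[definition]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}

\title[Landau damping and instability under expansion]{The sharp threshold for Landau damping on expanding backgrounds and the instability of the Maxwellian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the repulsive Vlasov-Poisson system near radial equilibria on a $3$-torus that expands with scale factor $a(t)=t^q$. For $q\in(0,\frac12)$, we prove that an analytic equilibrium with velocity tail $|v|^{-p}$ exhibits nonlinear Landau damping if and only if $pq<2$. For $4<p<2/q$, the density contrast decays like $\exp(-ct^{1-pq/2})$, and the power of $t$ is optimal. In particular, the Penrose condition does not imply damping under expansion. We further show that the Maxwellian is nonlinearly unstable for every $q\in(0,\frac23)$: there are arbitrarily small Gevrey perturbations that generate a plasma wave which is never damped and which drives the solution to the largest possible $L^1$-distance from equilibrium.
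\end{abstract}

\maketitle

\section{Introduction}

We study a collisionless gas of mutually repelling charges on $\T^3$, with length scales growing according to $a(t)=t^q$. In comoving coordinates, every radial probability density $\mu(v)=\tilde\mu(|v|)$ defines a homogeneous state $f_0(t,v)=\mu(a(t)v)$. A distribution $f\geq0$ with the same total charge evolves for $t\geq t_0>0$ by
\begin{subequations}\label{eq:vp}
\begin{gather}
\del_tf+a^{-1}v\cdot\del_xf-\frac{\dot a}{a}\,v\cdot\del_vf-a^{-1}\del_xW\cdot\del_vf=0\,,\\
\Delta W=-4\pi a^{-1}\rho\,,\qquad \rho=a^3\int_{\R^3}f\,dv-1\,.
\end{gather}
\end{subequations}
We speak of \emph{Landau damping} if the density contrast $\rho$ decays faster than any power of $t$, uniformly over a neighbourhood of $f_0$ in a Gevrey space with velocity weights.

Fajman and Urban \cite{FU} derived this model and established damping near the Poisson equilibrium $\mu\propto(\theta^2+|v|^2)^{-2}$ for $q<\frac12$; see Remark \ref{rem:FU} for the role of velocity weights in their result. Their linear theory depends on the explicit form of that background. Since every positive radial equilibrium is Penrose stable, they raise the possibility that the same bounds hold for all such equilibria \cite[Section 2.5.1]{FU}. The case of greatest physical interest is the Maxwellian. We show that the answer is negative, and we find the criterion that takes the place of the Penrose condition.

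\begin{theorem}[Rough statement of the main results]\label{thm:intro}
Let $a(t)=t^q$.
\begin{enumerate}
\item Let $q\in(0,\frac12)$ and let $\mu$ be radial and analytic with $\mu(v)\simeq(1+|v|)^{-p}$, $p>3$. Then nonlinear Landau damping occurs if and only if
\[pq<2\,.\]
For $4<p<2/q$ and sufficiently regular data, the density contrast decays like $\exp(-ct^{1-pq/2})$, and the power of $t$ cannot be improved.
\item The Maxwellian is nonlinearly unstable for every $q\in(0,\frac23)$. In every non-analytic Gevrey class it has arbitrarily small perturbations whose solutions are global and satisfy
\[\|\rho(t)\|_{L^\infty}\simeq a(t)^{-\frac14}\,,\qquad \frac{\|f(t)-f_0(t)\|_{L^1}}{\|f_0(t)\|_{L^1}}\longrightarrow2\qquad\text{as }t\to\infty\,.\]
\end{enumerate}
\end{theorem}

The precise statements are Theorems \ref{thm:damp}--\ref{thm:inst}. Thus power law expansion, however slow, destroys the stability of the Maxwellian that holds for $q=0$. The radiation era $q=\frac12$ is included. For the Poisson equilibrium, $p=4$ and the condition $pq<2$ happens to coincide with the condition $q<\frac12$ for phase mixing under free transport. This is why no second threshold appears in \cite{FU}.

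\subsection{Connection to previous work}

\subsubsection{The classical Vlasov-Poisson system}
On a static torus, the Penrose condition implies nonlinear Landau damping by the theorem of Mouhot and Villani \cite{MV}; see \cite{BMM,GNR} for Gevrey exponents $\gamma>\frac13$. Undamped nonlinear waves then exist arbitrarily close to a stable equilibrium in rough topologies \cite{LZ}, but not in these Gevrey classes.

On the whole space, long plasma waves are weakly damped, at a rate governed by the tail of $\mu$. For the linearised problem, this is analysed in \cite{GS,HNR,BMM2,IPWW}. Nonlinear results include \cite{IPWW2} for the Poisson equilibrium and the recent preprint \cite{Max} on the Maxwellian. In that setting the waves still decay by dispersion, which is not available on a torus. Fast plasma oscillations also govern the quasineutral limit on bounded time intervals \cite{Gre,BG}. System \eqref{eq:vp} performs this limit dynamically, because its comoving Debye length tends to zero.

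\subsubsection{Expanding backgrounds}
The closest earlier work is \cite{FU}, and we know of no other damping theorem for \eqref{eq:vp}. Without self-interaction, phase mixing on FLRW spacetimes with $q\leq\frac12$ is due to Taylor and Velozo Ruiz \cite{TVR}. For gravitating matter, stabilisation by fast expansion is proved in \cite{Rein,FMOOW}. In the physics literature, linear modes of a nonrelativistic plasma in an expanding universe were computed in a fluid approximation in \cite{DFK}. The amplitude $a^{-1/4}$ above is the one predicted by conservation of wave action for linear plasma waves, see \cite{DGF}.

\subsubsection{Origin of the methods}
Our linear estimate adapts Popov's multiplier from the theory of feedback systems with time-varying gain \cite{FZ,NT}. The use of sliding Gevrey norms to control plasma echoes comes from \cite{BMM,GNR}, and from \cite{FU} in the expanding setting. To construct the unstable solutions, we combine the level set (water bag) form of the Vlasov equation \cite{Besse} with integration along complex rays, as in the theory of irregular singular points \cite{Wasow}.

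\subsection{Organisation}
Section \ref{sec:prelim} contains the setup, the precise theorems and an outline of the proofs. Damping is proved in Sections \ref{sec:lin} and \ref{sec:nonlin}, its sharpness in Section \ref{sec:lower}, and instability in Section \ref{sec:inst}. Appendix \ref{sec:app} supplies two weighted estimates.

\section{Preliminaries, main theorems and proof overview}\label{sec:prelim}

\subsection{Notation and fundamentals}
The torus $\T^3=(\R/2\pi\Z)^3$ carries the measure of total mass one, and
\[\hat h_k(\xi)=\int_{\T^3\times\R^3}h(x,v)\,e^{-ik\cdot x-i\xi\cdot v}\,dx\,dv\,.\]
We write $\jb{y}=1+|y|$ and $|k,\xi|=|k|+|\xi|$, so that $|k,k\tau|=|k|\jb\tau$. The first unit vector is $e_1$. We fix a smooth even function $0\leq\chi\leq1$ supported in $[-\frac12,\frac12]$ and equal to one on $[-\frac14,\frac14]$. Constants never depend on time, on frequencies or on the size of the data.

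\begin{definition}[Equilibria]
Let $p>3$. A positive radial probability density $\mu$ belongs to $\mathcal E_p$ if it extends holomorphically to a tube $\{|\Im v|<\theta_0\}$ on which
\[|\mu(v)|\lesssim\jb v^{-p}\,,\qquad|\nabla\mu(v)|\lesssim\jb v^{-p-1}\,.\]
It has \emph{tail exponent} $p$ if, in addition, $\mu\gtrsim\jb v^{-p}$ on $\R^3$.
\end{definition}

After shrinking $\theta_0$, each higher derivative of $\mu$ is also $O(\jb v^{-p-1})$. The kappa distribution $c(\theta^2+|v|^2)^{-p/2}$ has tail exponent $p$. Maxwellians belong to every $\mathcal E_p$.

\begin{definition}[Data]
For $\gamma\in(0,1]$, $\lambda_0>0$ and $M\geq0$, let
\[\|h\|_{\mathcal X^{\lambda_0,\gamma}_M}=\sum_{|j|\leq2}\big\|e^{\lambda_0|k,\xi|^\gamma}\widehat{v^jh}\big\|_{L^2(\Z^3\times\R^3)}+\sum_{|j|\leq3}\big\|\jb v^M\del_{x,v}^jh\big\|_{L^\infty}\,.\]
A real function $\mathring h$ is \emph{admissible} if it has integral zero and $\mu+\mathring h\geq0$.
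\end{definition}

\subsection{Transforming the Vlasov-Poisson system}
As in \cite{FU}, we use the time $\tau=\int_{t_0}^ta^{-2}\,dt'$. With $F(\tau,x,v)=f(t,x,v/a)$ and $\omega=\sqrt{4\pi a}$, system \eqref{eq:vp} becomes
\begin{equation}\label{eq:F}
\del_\tau F+v\cdot\del_xF+E\cdot\del_vF=0\,,\quad E=\omega^2\nabla\Delta^{-1}\rho\,,\quad\rho=\int F\,dv-1\,.
\end{equation}
For $q\in(0,\frac12)$, the time $\tau$ ranges over $[0,\infty)$, and there are $\omega_0,\tau_0>0$ with
\[\omega^2=\omega_0^2(\tau+\tau_0)^\beta\,,\qquad\beta=\frac q{1-2q}\,,\qquad\jb\tau\simeq t^{1-2q}\,.\]
The profile $h(\tau,x,v)=F(\tau,x+\tau v,v)-\mu(v)$, with initial value $\mathring h$, satisfies
\begin{equation}\label{eq:h}
\del_\tau h+\mathbf b\cdot\nabla_{x,v}(h+\mu)=0\,,\qquad\mathbf b=(-\tau E,E)(\tau,x+\tau v)\,,
\end{equation}
and $\mathbf b$ is divergence-free. Writing $\hat\mu_j=\delta_{j0}\hat\mu$, this reads
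\begin{equation}\label{eq:hhat}
\del_\tau\hat h_k(\xi)=-\omega^2\sum_{l\neq0}\frac{l\cdot(\xi-k\tau)}{|l|^2}\,\hat\rho_l\,(\hat h+\hat\mu)_{k-l}(\xi-l\tau)\,.
\end{equation}
We have $\hat\rho_0=0$ and $\hat\rho_k(\tau)=\hat h_k(\tau,k\tau)$, hence
\begin{multline}\label{eq:volt}
\hat\rho_k(\tau)=\hat h_k(0,k\tau)\\
-\sum_{l\neq0}\int_0^\tau\omega(s)^2(\tau-s)\frac{k\cdot l}{|l|^2}\,\hat\rho_l(s)\,(\hat h+\hat\mu)_{k-l}(s,k\tau-ls)\,ds\,.
\end{multline}

\subsection{Well-posedness}\label{subsec:wp}
In Sections \ref{sec:nonlin} and \ref{sec:lower}, we first replace $E$ by its projection onto the modes $|k|\leq k_{\max}$. This gives a Vlasov equation with smooth interaction kernel, which has a global smooth nonnegative solution by the method of characteristics. The formulas above hold with $|l|\leq k_{\max}$, and only density modes with $|k|\leq k_{\max}$ are included in our norms.

All estimates will be independent of $k_{\max}$, and they include bounds on $\jb v^{p+1}\del^jh$ for $|j|\leq3$. By the Arzel\`a-Ascoli theorem, they pass to a solution of \eqref{eq:F}. Uniqueness follows from Gr\"onwall's inequality for $\|\jb v^4(F_1-F_2)\|_{L^\infty}$. We suppress $k_{\max}$ from now on.

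\subsection{Main theorems}

\begin{theorem}[Damping for $pq<2$]\label{thm:damp}
Let $q\in(0,\frac12)$ and let $\mu$ have tail exponent $p\in(3,2/q)$. Fix $\lambda_0>0$ and
\[\gamma\in\Big(\frac{1-q}{3-5q},1\Big)\,,\qquad\nu=\min\Big\{\gamma,\frac{1-pq/2}{1-2q}\Big\}\,.\]
There are $c,\epsilon_0>0$ such that every admissible $\mathring h$ with $\epsilon=\|\mathring h\|_{\mathcal X^{\lambda_0,\gamma}_{p+1}}\leq\epsilon_0$ generates a global solution with $|F-\mu|\lesssim\epsilon\mu$ and, for some $h_\infty$,
\begin{equation}\label{eq:main}
\big\|e^{c|k|^\nu}\hat\rho(\tau)\big\|_{\ell^2}+\big\|e^{c|k,\xi|^\nu}\big(\hat h(\tau)-\hat h_\infty\big)\big\|_{L^2}\lesssim\epsilon\,e^{-c\tau^\nu}\,.
\end{equation}
\end{theorem}

If $p>4$ and $\gamma$ is close to one, then $\jb\tau^\nu\simeq t^{1-pq/2}$. The next result shows that this rate and the condition $pq<2$ are both sharp, even for analytic, rapidly decreasing perturbations.

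\begin{theorem}[Lower bounds]\label{thm:lower}
Let $q\in(0,\frac12)$ and $\mu\in\mathcal E_p$ with $p>4$. There is a function $g$, lying in $\mathcal X_M^{\lambda_0,1}$ for some $\lambda_0>0$ and all $M$, and there are $C>0$, $\epsilon_n\to0$ and $t_n\to\infty$ with the following property. The datum $\epsilon_ng$ is admissible, its solution exists up to time $t_n$, and
\[|\hat\rho_{e_1}(\tau(t_n))|\geq\begin{cases}\exp\big(-Ct_n^{1-pq/2}\big)&\text{if }pq<2\,,\\ t_n^{-C}&\text{if }pq\geq2\,.\end{cases}\]
\end{theorem}

Since $pq\geq2$ forces $p>4$, these two theorems give part (1) of Theorem \ref{thm:intro}. Part (2) follows from the next one, in which $M$ is arbitrary for the Maxwellian.

\begin{theorem}[Undamped waves and instability]\label{thm:inst}
Let $q\in(0,\frac23)$ and $\mu\in\mathcal E_p$ with $p\geq4$. Let $M<p$, $\gamma\in(0,1)$ and $\lambda_0,\epsilon>0$. There is an admissible $\mathring h$ with $\|\mathring h\|_{\mathcal X_M^{\lambda_0,\gamma}}\leq\epsilon$ whose solution is smooth for all $t\geq t_0$ and satisfies, uniformly in $(x,v)$ as $t\to\infty$,
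\begin{gather*}
\rho=\eta\,\omega^{-\frac12}\big(\cos(x_1-\Theta)+o(1)\big)\,,\\
F=\mu_*(v-ue_1)+o(1)\,,\qquad u=\eta\,\omega^{\frac12}\big(\cos(x_1-\Theta)+o(1)\big)\,.
\end{gather*}
Here $\eta>0$ is a constant, $\mu_*$ is a compactly supported probability density, $u=u(t,x_1)$, and $d\Theta/dt=(1+o(1))\sqrt{4\pi}\,a^{-3/2}$. Moreover, $\|F-\mu\|_{L^1}\to2$.
\end{theorem}

Theorem \ref{thm:lower} concerns decay that is uniform on a neighbourhood of $\mu$, whereas Theorem \ref{thm:inst} exhibits individual undamped solutions. Neither describes the long-time behaviour of generic data near the Maxwellian.

\subsection{Proof overview and discussion}

\subsubsection{The linear analysis}
The threshold has a simple heuristic explanation. A plasma wave with $|k|=1$ has frequency close to $\omega$ and resonates with particles of speed $\omega$. Landau's formula gives it a damping rate proportional to $\omega^4\tilde\mu(\omega)$. The total damping is thus proportional to
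\[\int^\infty\tilde\mu\big(\sqrt{4\pi a(t)}\big)\,dt\simeq\int^\infty t^{-pq/2}\,dt\,,\]
which diverges faster than logarithmically exactly when $pq<2$. To prove the damping estimate we do not compute the wave. We pair the Volterra equation with a first order multiplier and use the sign of the imaginary part of the dispersion function. The same pairing, with a weight that grows faster than the damping allows, gives the lower bounds.

\subsubsection{The nonlinear analysis}
The term $l=k$ in \eqref{eq:volt} contains the spatial average of $h$ and has relative size $\epsilon\omega^2$. It is not a perturbation at late times. We therefore put a frozen and mollified copy of this average into the background. Pointwise bounds with the weight $\jb v^{p+1}$ ensure that it does not alter the tail. To accommodate the slow decay, we use a Fourier weight that is analytic with shrinking radius at moderate frequencies and of Gevrey type at high frequencies.

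\subsubsection{The unstable solutions}
We cut off $\mu$ at a large speed and look for a travelling wave with slowly varying amplitude and speed. Its existence follows from a contraction argument on a complex half-plane of times. There, all non-resonant components can be inverted with the gain of one derivative. The speed is fixed by a solvability condition and the amplitude by conservation of momentum.

\begin{remark}[Velocity weights]\label{rem:FU}
Theorem \ref{thm:inst} applies to the Poisson equilibrium with $M<4$. Hence a weighted smallness condition is indispensable when $\gamma<1$. Such a condition is used in the proof of \cite[Theorem 2.8]{FU}, though it is absent from the statement. We also note that \cite[Lemma 4.4, Case 2b)(1)]{FU} treats the term $l=k$ as decaying, while the integral $\int_{\tau/2}^\tau\jb{\tau-s}^{1-\sigma}ds$ occurring there is of order one. We use no estimate from \cite{FU}.
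\end{remark}

\section{Linear damping}\label{sec:lin}

For a function $m$ on $\R$, set
\[K(r)=r\,\hat m(r)\,\mathbf 1_{r\geq0}\,,\qquad L(z)=\int_0^\infty e^{-zr}K(r)\,dr\,.\]
The main example is the marginal $m_\mu(u)=\int_{\R^2}\mu(u,v_\perp)\,dv_\perp$, which satisfies
\begin{equation}\label{eq:marg}
m_\mu'(u)=-2\pi u\,\tilde\mu(|u|)\,.
\end{equation}
For $\mu\in\mathcal E_p$, it meets the hypotheses of the following lemma for small $\alpha$.

\begin{lemma}[Dispersion function]\label{lem:L}
Let $p>3$ and $\alpha\in(0,1]$. Let $m$ be real on $\R$ and holomorphic near $\{|\Im u|\leq\alpha\}$. Assume that $|m|\leq B\jb u^{2-p}$ and $|m^{(j)}|\leq B\jb u^{1-p}$, $j=1,2,3$, on this strip. Then, for $|\Re z|\leq\alpha$ and $y\in\R$,
\begin{gather}
|L(z)|\lesssim_pB\jb z^{-2}\,,\qquad|L'(z)|\lesssim_pB\big(\jb z^{-3}+\jb z^{1-p}\big)\,,\label{eq:Lbd}\\
L(iy)=-\operatorname{p.v.}\int\frac{m'(u)}{u+y}\,du-i\pi m'(-y)\,.\label{eq:plemelj}
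\end{gather}
If $p>4$ and $\int m=1$, then, with $\delta_0=\min\{p-4,1\}$ and for large $|z|$,
\begin{equation}\label{eq:Lasy}
L(z)=z^{-2}\big(1+O(|z|^{-\delta_0})\big)\,,\qquad L'(z)=-2z^{-3}\big(1+O(|z|^{-\delta_0})\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
The Fourier transform of $m(\cdot-i\lambda)$ is $e^{\lambda r}\hat m(r)$. Hence, for $j=0,1$,
\[L^{(j)}(-\lambda+iy)=(-1)^j(j+1)!\int m(u-i\lambda)\,\big(0^++i(u+y)\big)^{-2-j}\,du\,.\]
An integration by parts and Plemelj's formula give \eqref{eq:plemelj}. Write $m(\cdot-i\lambda)=m_1+m_2$, where $m_1$ carries the cutoff $\chi((u+y)/\jb y)$. The first three derivatives of $m_1$ are $O(B\jb y^{1-p})$. After one integration by parts, $m_1$ therefore contributes $O(B\jb y^{1-p}\log(2+|y|))$ for $j=0$ and $O(B\jb y^{1-p})$ for $j=1$.

On the support of $m_2$ we have $|u+y|\geq\jb y/4$, so $m_2$ contributes $O(B\jb y^{-2-j})$. This proves \eqref{eq:Lbd}. On the same set, $|(u+y)^{-2-j}-y^{-2-j}|\lesssim|u||y|^{-3-j}$ for $|y|\geq1$. If $p>4$, then $\int|um_2|\lesssim B$ and $\int|m_1|\lesssim B/|y|$, which yields \eqref{eq:Lasy}.
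\end{proof}

For $k\neq0$ and continuous $S$, consider
\begin{equation}\label{eq:abs}
\rho(\tau)+\int_0^\tau(\tau-s)\,\hat m(|k|(\tau-s))\,\omega(s)^2\rho(s)\,ds=S(\tau)\,.
\end{equation}
In the variable $r=|k|\tau$, this equation takes the form
\begin{equation}\label{eq:abs2}
\rho+K*(\rho/b)=S\,,\qquad b=|k|^2\omega^{-2}\,,\qquad0\leq-\frac{b'}b\leq\frac\beta r\,.
\end{equation}
The classical energy of a single-humped profile gives a first bound.

\begin{lemma}[Polynomial bound]\label{lem:energy}
Suppose that $\|\jb um'\|_{L^1}\lesssim1$ and $(u_0-u)m'(u)\geq0$ for some $|u_0|\leq1$. Then solutions to \eqref{eq:abs} satisfy
\[|\rho(\tau)|\lesssim\jb\tau^{2+\beta}\sup_{[0,\tau]}|S|\,.\]
\end{lemma}

\begin{proof}
We use \eqref{eq:abs2} and first take $S\in C^1$ with $S(0)=0$. Let $\phi=\rho/b$ and
\[X(r,u)=\int_0^re^{-iu(r-s)}\phi(s)\,ds\,,\qquad\mathcal H=\int(u_0-u)m'\,|X|^2\,du\geq0\,.\]
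Since $K*\phi=-i\int m'X\,du$ and $\int m'=0$, we have
\[(\del_r+iu_0)(K*\phi)=\int(u_0-u)m'X\,du\,.\]
Thus $b\mathcal H'=2\Re\big[\bar\rho\,(\del_r+iu_0)(S-\rho)\big]$. As $b'\leq0$, it follows that
\[(b\mathcal H+|\rho|^2)'\leq2|\rho|\,|S'+iu_0S|\,,\qquad\text{so}\qquad|\rho(r)|\leq\int_0^r|S'+iu_0S|\,.\]
For general $S$, apply this to $\rho-S$, whose source is $-K*(S/b)$. Both $K$ and $K'$ are bounded, so $|\rho-S|\lesssim r^2b^{-1}\sup|S|=\tau^2\omega^2\sup|S|$.
\end{proof}

\begin{prop}[Damping near a perturbed background]\label{prop:lin}
Let $q,\mu,\nu$ be as in Theorem \ref{thm:damp}. There are $c_0,\epsilon_*\in(0,1)$ with the following property. Let $T\geq0$ and $\alpha=c_0\jb T^{\nu-1}$. Let $n:\R^3\to\R$ satisfy $|\del^jn|\leq\epsilon_*\jb v^{-p-1}$ for $|j|\leq3$, and define $m$ by
\[\hat m(r)=\hat m_\mu(r)+\chi(\alpha r)\,\hat n(rk/|k|)\,.\]
Then solutions to \eqref{eq:abs} satisfy
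\begin{equation}\label{eq:lin}
|\rho(T)|\lesssim|k|\jb T^{4+3\beta}\sup_{\tau\leq T}e^{-\alpha|k|(T-\tau)}|S(\tau)|\,.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: The marginal.} Every marginal of $n$ is $O(\epsilon_*\jb u^{1-p})$, together with its first three derivatives. For $|\lambda|\leq\alpha$, the multiplier $e^{\lambda r}\chi(\alpha r)$ has a kernel of size $O(\alpha^{-1}\jb{u/\alpha}^{-p-1})$, so it preserves these bounds. Hence Lemma \ref{lem:L} applies to $m$ with $B\lesssim1$ and to $m-m_\mu$ with $B\lesssim\epsilon_*$.

By \eqref{eq:marg}, $m_\mu''(0)<0$ and $-um_\mu'\gtrsim u^2\jb u^{-p}$. For small $\epsilon_*$, the function $m'$ thus has a zero $u_0=O(\epsilon_*)$ with
\begin{equation}\label{eq:hump}
(u_0-u)\,m'(u)\gtrsim(u-u_0)^2\jb u^{-p}\,.
\end{equation}
In particular, Lemma \ref{lem:energy} applies. Also, $L(0)=2\pi\int_\R\tilde\mu(|u|)\,du+O(\epsilon_*)$.

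\emph{Step 2: A frequency inequality.} Choose $b_*\simeq\jb T^{-\beta}$ such that $b_*\leq\min\{1,\omega(T)^{-2}\}$. We claim that
\begin{equation}\label{eq:popov}
\Psi(y):=\Re\big[(\alpha+i(y+u_0))\,L(-\alpha+iy)\big]\geq-\tfrac14\alpha b_*\qquad\text{for all }y\in\R\,.
\end{equation}
By \eqref{eq:Lbd}, \eqref{eq:plemelj} and \eqref{eq:hump},
\[\Psi(y)\geq c\,\frac{(y+u_0)^2}{\jb y^{p}}+\alpha\Re L(-\alpha+iy)-C\alpha|y+u_0|\big(\jb y^{-3}+\jb y^{1-p}\big)\,.\]
If $|y+u_0|\leq c_1$ for a small fixed $c_1$, the second term dominates the third, since $\Re L(0)\gtrsim1$. If $|y+u_0|\geq c_1$ and $c_0$ is small, then
\[\Psi(y)\geq c\jb y^{2-p}-C\alpha\jb y^{-2}\,.\]
For $p\leq4$, the right-hand side is nonnegative. For $p>4$, it is negative only if $\jb y^{p-4}\gtrsim\alpha^{-1}$, so $\Psi\geq-C\alpha^{1+2/(p-4)}$. The definition of $\nu$ gives $1-\nu\geq\beta(p-4)/2$, and \eqref{eq:popov} follows for small $c_0$.

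\emph{Step 3: Coercivity.} Let $r_*=|k|T$ and $r_1=\beta/\alpha$. If $r_*\leq r_1$, then \eqref{eq:lin} follows from Lemma \ref{lem:energy}. Otherwise, let $\tilde b$ equal $b$ on $[r_1,r_*]$ and extend it continuously to $\R$ by constants. Then $\tilde b\geq b_*$ and $|\tilde b'|\leq\alpha\tilde b$.

Let $\mathcal K$ be convolution with $e^{\alpha r}K(r)$. By \eqref{eq:Lbd}, it is bounded from $L^2(\R)$ to $H^2(\R)$. For $\psi\in H^1(\R)$, \eqref{eq:popov} gives
\begin{align*}
\Re\int\bar\psi\,(\alpha+\del_r+iu_0)(\tilde b\psi+\mathcal K\psi)\,dr&=\int\big(\alpha\tilde b+\tfrac12\tilde b'\big)|\psi|^2\,dr+\frac1{2\pi}\int\Psi|\hat\psi|^2\,dy\\
&\geq\tfrac14\alpha b_*\|\psi\|_{L^2}^2\,.
\end{align*}
Suppose that $\tilde\rho+\mathcal K(\tilde\rho/\tilde b)=\Sigma$ with $\tilde\rho,\Sigma\in L^2(0,\infty)$. Then $\psi=(\tilde\rho-\Sigma)/\tilde b$, extended by zero, lies in $H^1(\R)$ and solves $\tilde b\psi+\mathcal K\psi=-\mathcal K(\Sigma/\tilde b)$. Consequently,
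\begin{equation}\label{eq:coer}
\|\tilde\rho-\Sigma\|_{H^1}=\|\mathcal K(\psi+\Sigma/\tilde b)\|_{H^1}\lesssim\alpha^{-1}b_*^{-2}\|\Sigma\|_{L^2}\,.
\end{equation}
The same bound holds with $\tilde b/\vartheta$ in place of $\tilde b$, uniformly in $\vartheta\in(0,1]$. By the method of continuity, $1+\mathcal K\tilde b^{-1}$ is invertible on $L^2(0,\infty)$.

\emph{Step 4: Conclusion.} On $[0,r_*]$, the function $\tilde\rho=e^{\alpha r}\tilde b\rho/b$ solves this equation with
\[\Sigma=e^{\alpha r}\big(S+(\tilde b/b-1)\rho\big)\,.\]
There we have $|\tilde b/b-1|\leq\mathbf 1_{r\leq r_1}$, so Lemma \ref{lem:energy} yields $|\Sigma|\lesssim\jb T^{2+\beta}\sup_{r\leq r_*}e^{\alpha r}|S|$. Extend $\Sigma$ by zero. By uniqueness for Volterra equations, the $L^2$-solution agrees with $\tilde\rho$ on $[0,r_*]$. Now \eqref{eq:lin} follows from \eqref{eq:coer}, the embedding $H^1\subset L^\infty$ and $\alpha^{-1}b_*^{-2}r_*^{1/2}\lesssim|k|\jb T^{2+2\beta}$.
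\end{proof}

\section{Nonlinear damping}\label{sec:nonlin}

We now prove Theorem \ref{thm:damp}. Put $\kappa=(1+\beta)/2$. The condition on $\gamma$ is equivalent to $\gamma>\kappa(1-\gamma)$. We set
\[\delta=\tfrac12\min\{\nu,\gamma-\kappa(1-\gamma)\}\,,\qquad\lambda=\tfrac14\min\{c_0,\lambda_0\}\,,\qquad\sigma=\frac{11+7\beta}{1-\nu}\,,\]
and define, for $r\geq0$ and $X=(k,\xi)$,
\[\Phi_\tau(r)=\lambda\big(1+\jb\tau^{-\delta}\big)\min\big\{r^\gamma,\jb\tau^{\nu-1}r\big\}\,,\qquad A_\tau(X)=e^{\Phi_\tau(|X|)}\jb X^\sigma\,.\]
The function $\Phi_\tau$ is increasing, concave and subadditive. Its Lipschitz constant is at most $2\lambda\jb\tau^{\nu-1}$. For $s\leq T$, the definition gives
\begin{gather}
\Phi_s(r)-\Phi_T(r)\geq\tfrac\delta2(T-s)\jb T^{-1-\delta}\,\Phi_T(r)\,,\label{eq:slide}\\
\Phi_T(r)\geq\lambda r^\nu\qquad\text{if }r\geq\jb T\,,\label{eq:Philow}\\
\Phi_T(|k|\jb T)\gtrsim_{C_1}|k|\jb T^{2\delta}\qquad\text{if }|k|\leq C_1\jb T^\kappa\,.\label{eq:Phiecho}
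\end{gather}
The constant $C_1\geq1$ will be fixed at the end. On an interval $[0,\tau_{Boot}]$, we use the quantities
\begin{gather*}
G(\tau)^2=\sum_{|j|\leq2}\big\|A_\tau\widehat{v^jh}\big\|_{L^2}^2\,,\qquad H_k(\tau)=\sup_\xi A_\tau(k,\xi)|\hat h_k(\tau,\xi)|\,,\\
\varrho_k=\frac{|\hat\rho_k|}{|k|}\,,\qquad D_k=\sup_{\tau\leq\tau_{Boot}}\jb\tau^{3+\beta}A_\tau(k,k\tau)\varrho_k(\tau)\,,\qquad D=\|(D_k)_{k\neq0}\|_{\ell^2}\,.
\end{gather*}
Our weights vary by a bounded factor on unit balls in $\xi$. The embedding $H^2\subset L^\infty$ on such balls therefore gives
\begin{equation}\label{eq:sob}
\|(H_k(\tau))_k\|_{\ell^2}\lesssim G(\tau)\,,\qquad|\hat h_k(0,\xi)|\lesssim\epsilon\,e^{-\lambda_0|k,\xi|^\gamma}\,.
\end{equation}

\begin{ass}[Bootstrap assumption]\label{ass:boot}
The number $\bar\epsilon=\epsilon+D$ is at most a small constant, chosen independently of $\tau_{Boot}$.
\end{ass}

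\subsection{Bounds on the distribution}

\begin{lemma}\label{lem:h}
Under Assumption \ref{ass:boot}, for $\tau\leq\tau_{Boot}$,
\[G(\tau)+\sum_{|j|\leq3}\|\jb v^{p+1}\del_{x,v}^jh(\tau)\|_{L^\infty}\lesssim\bar\epsilon\,.\]
This holds for any $\mu\in\mathcal E_p$ and $\sigma\geq7$, and also with $\Phi$ replaced by zero.
\end{lemma}

\begin{proof}
We have $\|\mathbf b\|_{C^3}\lesssim\omega^2\jb\tau\sum_l(|l|\jb\tau)^3\varrho_l\lesssim D\jb\tau^{-2}$ and $|\del^j\nabla\mu|\lesssim\jb v^{-p-1}$. Differentiating \eqref{eq:h} and integrating along characteristics proves the pointwise bounds.

The functions $h^j=v^jh$, $|j|\leq2$, solve the triangular system
\[\del_\tau h^j+\mathbf b\cdot\nabla h^j=-E\cdot v^j\nabla\mu+\sum_ij_iE_i\,h^{j-e_i}\,,\]
with $E$ evaluated at $x+\tau v$. Given $E$, this system is linear, and the following energy estimate is justified by a frequency truncation. The Fourier transform of $\mathbf b$ consists of point masses of size $O(\omega^2\jb\tau\varrho_l)$ at $Y=(l,l\tau)$. Since $\mathbf b$ is divergence-free, only its commutator with $A=A_\tau$ contributes. For $X=Y+Z$ and $\Phi=\Phi_\tau$, we claim that
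\[\frac{|A(X)-A(Z)|\,|Z|}{A(Y)A(Z)}\lesssim\jb Z^{1-\sigma}+\jb Y^{1-\sigma}\big(1+\Phi(|X|)\big)^{\frac12}\big(1+\Phi(|Z|)\big)^{\frac12}\,.\]
If $|Y|\geq|Z|/2$, subadditivity gives the first term as a bound. Otherwise $|X|\simeq|Z|$. Regarding $A$ as a function of the radius $r$, we have $rA'(r)\leq(\sigma+\Phi(r))A(r)$ by concavity. For $r$ between $|X|$ and $|Z|$, we also have $A(r)\lesssim A(Z)A(Y)\jb Y^{-\sigma}$. Integrating $A'$ gives the second term.

Let $\tilde G$ be defined like $G$ with the additional weight $\Phi^{1/2}$. Note that $\omega^2\jb\tau\|A(l,l\tau)\varrho_l\|_{\ell^2}\lesssim D\jb\tau^{-2}$. Also, $A(0,\cdot)\widehat{v^j\nabla\mu}$ is bounded in $L^2$ by the Paley-Wiener theorem. The Cauchy-Schwarz inequality in $\xi$, Young's inequality in $(k,l)$ and \eqref{eq:slide} now yield
\[\tfrac12\del_\tau G^2+\tfrac\delta2\jb\tau^{-1-\delta}\tilde G^2\lesssim D\jb\tau^{-2}\big(G+G^2+\tilde G^2\big)\,.\]
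For small $D$ the last term is absorbed, and $G(0)\lesssim\epsilon$ gives the claim.
\end{proof}

\subsection{Bounds on the source}

\begin{lemma}[Low modes]\label{lem:low}
If $T\leq\tau_{Boot}$ and $1\leq|k|\leq C_1\jb T^\kappa$, then
\[\jb T^{3+\beta}A_T(k,kT)\varrho_k(T)\lesssim_{C_1}(\epsilon+\bar\epsilon D)\,|k|^{-2}\,.\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:h}, we may apply Proposition \ref{prop:lin} with $n=\int h(T/2,x,\cdot)\,dx$. Define $\tilde h_j=\hat h_j$ for $j\neq0$ and
\[\tilde h_0(s,\xi)=\hat h_0(s,\xi)-\chi(\alpha|\xi|)\,\hat h_0(T/2,\xi)\,.\]
By \eqref{eq:volt}, $\hat\rho_k$ solves \eqref{eq:abs} with a source satisfying
\begin{equation}\label{eq:S}
|S(\tau)|\leq|\hat h_k(0,k\tau)|+|k|\sum_{l\neq0}\int_0^\tau\omega(s)^2(\tau-s)\,\varrho_l(s)\,|\tilde h(s,Z)|\,ds\,,
\end{equation}
where $Z=(k-l,k\tau-ls)$.

Let $s'=\max\{s,T/2\}$. We claim that
\begin{equation}\label{eq:htilde}
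e^{\Phi_{s'}(|Z|)}|\tilde h(s,Z)|\lesssim\bar\epsilon\,\mathfrak w\,,\qquad\mathfrak w=\begin{cases}\jb T^{-(1-\nu)\sigma}&\text{if }l=k,\ s\geq T/2\,,\\ \jb Z^{-\sigma}&\text{otherwise.}\end{cases}
\end{equation}
The second case follows from \eqref{eq:sob}. For the first, \eqref{eq:hhat} gives $e^{\Phi_s(|\xi|)}|\del_s\hat h_0|\lesssim\bar\epsilon D\jb s^{-2-\sigma}$, which controls $\hat h_0(s)-\hat h_0(T/2)$. The remaining piece $(1-\chi(\alpha|\xi|))\hat h_0(T/2,\xi)$ is supported where $|\xi|\gtrsim\jb T^{1-\nu}$, and \eqref{eq:sob} applies to it.

We insert \eqref{eq:S} into \eqref{eq:lin}. The function $2\Phi_T(r)$ is $\alpha$-Lipschitz and at most $\lambda_0r^\gamma$. Hence
\[e^{-\alpha|k|(T-\tau)}|\hat h_k(0,k\tau)|\lesssim\epsilon\,e^{-2\Phi_T(|k|\jb T)}\,,\]
and by \eqref{eq:Philow} the data contribute $O(\epsilon|k|^{-2})$.

The function $\Phi_{s'}$ is $\alpha$-Lipschitz as well, and $T-s'\geq(T-s)/2$. Using \eqref{eq:slide}, \eqref{eq:Phiecho} and subadditivity, we obtain
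\[\Phi_T(|k|\jb T)-\alpha|k|(T-\tau)\leq\Phi_s(|l|\jb s)+\Phi_{s'}(|Z|)-c|k|(T-s)\jb T^{\delta-1}\,.\]
The nonlinear terms therefore contribute at most a multiple of
\[\bar\epsilon D\,\jb T^{9+5\beta+\kappa}\sup_{s\leq\tau\leq T}J\,,\qquad J=e^{-c|k|(T-s)\jb T^{\delta-1}}\sum_{l\neq0}\Big(\frac{|k|\jb T}{|l|\jb s}\Big)^\sigma\mathfrak w\,.\]
If $|k|(T-s)\geq T/4$, then $J$ decays faster than any power of $\jb T$. Otherwise $s\geq3T/4$, and for $l\neq k$ we have
\[|k\tau-ls|\geq|k-l|s-|k|(\tau-s)\geq\tfrac12|k-l|T\,.\]
The summands with $l\neq k$ are then $O(\jb T^{-\sigma}(|l|^{-\sigma}+|k-l|^{-\sigma}))$, and the summand with $l=k$ is $O(\jb T^{-(1-\nu)\sigma})$. In all cases $J\lesssim\jb T^{-11-7\beta}$. The contribution is thus $\lesssim\bar\epsilon D\jb T^{-2\kappa}\lesssim_{C_1}\bar\epsilon D|k|^{-2}$.
\end{proof}

\begin{lemma}[High modes]\label{lem:high}
If $T\leq\tau_{Boot}$ and $|k|\geq C_1\jb T^\kappa$, then
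\begin{multline*}
\jb T^{3+\beta}A_T(k,kT)\varrho_k(T)\lesssim\epsilon|k|^{-2}+C_1^{-2}\sum_{l\neq0}\jb{k-l}^{3-\sigma}D_l\\
+D\sum_{l\neq0}|l|^{-\sigma}\int_0^{\tau_{Boot}}\jb s^{-2}H_{k-l}(s)\,ds\,,
\end{multline*}
with a constant independent of $C_1$.
\end{lemma}

\begin{proof}
We estimate \eqref{eq:volt} directly. The data give the first term. Let $Z=(k-l,kT-ls)$. By \eqref{eq:slide} and \eqref{eq:Philow},
\[\frac{A_T(k,kT)}{A_s(l,ls)A_s(Z)}\lesssim e^{-c(T-s)\jb T^{\delta-1}}\Big[(|l|\jb s)^{-\sigma}+\jb Z^{-\sigma}\Big]\,,\]
and the exponential is $\lesssim(\jb s/\jb T)^{4+\beta}$. Since $A_s(0,\cdot)\hat\mu$ is bounded, it remains to estimate
\[\sum_{l\neq0}D_l\int_0^T\big(H_{k-l}(s)+\delta_{kl}\big)\Big[|l|^{-\sigma}\jb s^{-2}+\jb T^\beta(T-s)\jb Z^{-\sigma}\Big]\,ds\,.\]
The first term in the square bracket produces the last term of the claim and $O(|k|^{-\sigma}D_k)=O(C_1^{-2}D_k)$. For the second, we use $H_{k-l}\lesssim1$ and
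\[|k|(T-s)\leq|kT-ls|+|k-l|s\leq\jb T|Z|\,.\]
This gives
\[\jb T^\beta\int_0^T\frac{T-s}{\jb Z^{\sigma}}\,ds\lesssim\frac{\jb T^{1+\beta}}{|k||l|}\jb{k-l}^{2-\sigma}\lesssim\frac{\jb T^{2\kappa}}{|k|^2}\jb{k-l}^{3-\sigma}\,.\qedhere\]
\end{proof}

\subsection{Closing the bootstrap argument}

\begin{proof}[Proof of Theorem \ref{thm:damp}]
In Lemmas \ref{lem:low} and \ref{lem:high}, take the supremum over $T$ and then the $\ell^2$-norm in $k$. The inequalities of Young and Minkowski give
\[D\leq C\,C_1^{-2}D+C(C_1)\,(\epsilon+\bar\epsilon D)\,.\]
Choose first $C_1$ large and then the constant in Assumption \ref{ass:boot} small. Then $D\lesssim\epsilon$, which improves the assumption if $\epsilon_0$ is small. Since $D$ involves finitely many modes (Section \ref{subsec:wp}), it is continuous in $\tau_{Boot}$, and it is $O(\epsilon)$ initially. Hence $D\lesssim\epsilon$ for all times.

Lemma \ref{lem:h} now gives $|F-\mu|\lesssim\epsilon\mu$, and \eqref{eq:Philow} gives the bound on $\rho$ in \eqref{eq:main}. From \eqref{eq:hhat} we obtain
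\[\big\|e^{\Phi_\tau(|k,\xi|)/4}\del_\tau\hat h\big\|_{L^2}\lesssim\omega^2\jb\tau\,(1+G)\sum_le^{\Phi_\tau(|l|\jb\tau)/4}\varrho_l\lesssim\epsilon\,e^{-\frac34\lambda\jb\tau^\nu}\,.\]
By \eqref{eq:Philow}, $\lambda r^\nu\leq\Phi_\tau(r)+\lambda\jb\tau^\nu$ for all $r$. Thus $\|e^{\lambda|k,\xi|^\nu/4}\del_\tau\hat h\|_{L^2}\lesssim\epsilon e^{-\lambda\jb\tau^\nu/2}$, and integration in time completes the proof.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We turn to Theorem \ref{thm:lower}. The classes $\mathcal E_p$ shrink as $p$ grows, so we may assume $4<p\leq2/q$. In this section $m=m_\mu$ and $k=e_1$. For constants $\Lambda,T_0$ and for $\tau\geq T_0$, let
\begin{equation}\label{eq:Gamma}
\Gamma(\tau)=\Lambda\int_{T_0}^\tau\omega(s)^{4-p}\,ds\,.
\end{equation}
This is comparable to $\Lambda t^{1-pq/2}$ at late times if $pq<2$, and to $\Lambda\log t$ if $pq=2$.

\begin{prop}[Linear lower bound]\label{prop:lower}
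There are $\Lambda,T_0\geq1$ and $\ell\in(0,1)$ such that, for every nonzero $S\in C_c^\infty(T_0-\ell,T_0+\ell)$ with $S\geq0$, the solution of
\[\rho+K*(\omega^2\rho)=S\]
is not $O(e^{-2\Gamma})$ as $\tau\to\infty$.
\end{prop}

\begin{proof}
We choose $\Lambda$, $T_0$ and $\ell$ in this order. Below, $o(1)$ refers to $T_0\to\infty$ for fixed $\Lambda$, uniformly in $\ell$ and $S$. All other constants are independent of $\Lambda$ once $T_0$ is large.

\emph{Step 1: Setup.} By \eqref{eq:marg} and \eqref{eq:plemelj}, $\Im L(iy)=-2\pi^2y\tilde\mu(|y|)$ and $L(0)>0$. So $L$ has no zero on the imaginary axis, and \eqref{eq:Lasy} gives $|L|\simeq\jb z^{-2}$ on a strip $|\Re z|\leq\theta$. There, $Q(z)=1/L(z)-z^2$ is holomorphic and
\begin{equation}\label{eq:Q}
|Q'(z)|\lesssim\jb z^{1-\delta_0}\,,\qquad y\,\Im Q(iy)\lesssim\jb y^{6-p}\,.
\end{equation}

Fix a smooth nondecreasing function $\iota$ with $\iota=\frac12$ on $(-\infty,\frac14]$ and $\iota(s)=s$ for $s\geq\frac34$. On all of $\R$, define
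\[b(\tau)=\omega\big(T_0\,\iota(\tau/T_0)\big)^{-2}\,,\qquad\Gamma'=\Lambda b^{(p-4)/2}\,,\qquad\Gamma(T_0)=0\,.\]
Then $b=\omega^{-2}$ on the support of $\rho$. The function $b$ and every derivative of $\log b$ and of $\Gamma$ are $o(1)$ uniformly. Hence Lemma \ref{lem:app} applies to products of powers of $b$ and $e^\Gamma$.

Normalise $S$ so that $\mathsf f=\omega^2S$ has integral one, and suppose that $\rho=O(e^{-2\Gamma})$. For large $\Lambda$, we then have $b^{-2}e^\Gamma\rho\in L^2$. Define the real functions
\[\varphi=S-\rho=K*(\omega^2\rho)\,,\qquad\psi=e^\Gamma\varphi\,.\]
Lemma \ref{lem:app} gives $b^{-1}\psi\in H^2$, so all norms below are finite. By the Fourier transform,
\begin{equation}\label{eq:osc}
\varphi''+Q(\del)\varphi+b^{-1}\varphi=\mathsf f\,.
\end{equation}

\emph{Step 2: The solution has high frequency.} We claim that, for $\varsigma>0$ and any weight $u=C'b^j$ with $j\geq0$,
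\begin{equation}\label{eq:loc}
\|u\psi\|_{H^{1-\varsigma}}\lesssim\|ub^{\varsigma/2}\psi\|_{H^1}+o(1)\,.
\end{equation}
Write \eqref{eq:osc} as $\varphi=b\,\mathsf f-b\,L(\del)^{-1}\varphi$. For $s\leq-1$ and any real $j$, Lemma \ref{lem:app}(1) and $L^1\subset H^{-1}$ give
\begin{equation}\label{eq:loc0}
\|u\psi\|_{H^s}\lesssim\|ub\psi\|_{H^{s+2}}+(ub)(T_0)\,.
\end{equation}
For $\varsigma\leq2$, apply Lemma \ref{lem:app}(2) to $u\psi$, and then \eqref{eq:loc0} with $s=-1$ and the weight $ub^{\varsigma/2-1}$. This gives \eqref{eq:loc}. Larger $\varsigma$ follow by induction from \eqref{eq:loc0} with $s=1-\varsigma$.

Let $I=\int\Gamma'(\psi')^2$. We first use \eqref{eq:loc} with $u=\sqrt{\Gamma'}$. Multiplication by $b^{\varsigma/2}$ has norm $o(1)$ on $H^1$, so the choices $\varsigma=1$ and then $\varsigma=\delta_0$ yield
\begin{equation}\label{eq:loc1}
\|\sqrt{\Gamma'}\psi\|_{H^1}\lesssim\sqrt I+o(1)\,,\qquad\|\sqrt{\Gamma'}\psi\|_{H^{1-\delta_0}}\leq o(1)(\sqrt I+1)\,.
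\end{equation}
Next, the choice $u=1$, $\varsigma=(p-4)/2$ gives
\begin{equation}\label{eq:loc2}
\|\psi\|_{H^{3-p/2}}^2\lesssim\Lambda^{-1}I+o(1)\,.
\end{equation}

\emph{Step 3: Energy balance.} With $\mathcal C=e^\Gamma Q(\del)e^{-\Gamma}-Q(\del)$, equation \eqref{eq:osc} becomes
\[\psi''-2\Gamma'\psi'+\big(b^{-1}+\Gamma'^2-\Gamma''\big)\psi+Q(\del)\psi+\mathcal C\psi=e^\Gamma\mathsf f\,.\]
On the support of $\psi$, we have $(b^{-1})'\simeq\tau^{\beta-1}$ and $(\Gamma'^2-\Gamma'')'=o(1)\tau^{-1}$. The coefficient in brackets is therefore increasing there. Multiplying by $\psi'$ and integrating gives
\[\int e^\Gamma\mathsf f\psi'+2I\leq\int\psi'\,Q(\del)\psi+\int\psi'\,\mathcal C\psi\,.\]
The first term on the right equals $\frac1{2\pi}\int y\,\Im Q(iy)|\hat\psi|^2\,dy$. By \eqref{eq:Q} and \eqref{eq:loc2}, it is at most $C\Lambda^{-1}I+o(1)$.

The operator $(\Gamma')^{-1/2}\mathcal C(\Gamma')^{-1/2}$ has the form treated in Lemma \ref{lem:app}(1), with
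\[P=-Q'\,,\qquad\mathsf a(\tau,r)=\frac{e^{\Gamma(\tau)-\Gamma(\tau-r)}-1}{r\sqrt{\Gamma'(\tau)\Gamma'(\tau-r)}}\,.\]
The required bounds on $\mathsf a$ follow by writing its numerator as the integral of $\Gamma'e^{\Gamma-\Gamma(\tau-r)}$ over $[\tau-r,\tau]$. By \eqref{eq:Q} and \eqref{eq:loc1}, the second term is thus at most $o(1)(I+1)$. Fixing $\Lambda$ and then $T_0$ large, we conclude that
\begin{equation}\label{eq:contra}
\int e^\Gamma\mathsf f\psi'\leq\tfrac14\,.
\end{equation}

\emph{Step 4: The injected energy.} Now let $\ell\to0$. We have $\varphi=K*(\mathsf f-\omega^2\varphi)$ and $K\in C^1([0,\infty))$ with $K(0)=0$, $K'(0)=1$. On $(T_0-\ell,T_0+\ell)$, this implies that $\varphi$ and $\varphi'(\tau)-\int_0^\tau\mathsf f$ tend to zero, uniformly in $\tau$ and $S$. Hence the left-hand side of \eqref{eq:contra} tends to $\frac12$. This is a contradiction for small $\ell$.
\end{proof}

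\begin{proof}[Proof of Theorem \ref{thm:lower}]
Choose a nonzero Schwartz function $g_0\geq0$ on $\R^3$ whose Fourier transform is nonnegative and supported in $\{|\xi|<\ell\}$. Let
\[g=g_0(v)\big(1+\cos(x_1+T_0v_1)\big)-c\,\mu(v)e^{-|v|^2}\,,\]
with $c$ chosen so that $g$ has integral zero. Then $g$ has the stated regularity, and $\epsilon g$ is admissible for small $\epsilon>0$. The source $\hat g_{e_1}(\tau e_1)=\frac12\hat g_0((\tau-T_0)e_1)$ is covered by Proposition \ref{prop:lower}. So the corresponding linear solution satisfies $|\rho_{lin}(T_n)|\geq e^{-2\Gamma(T_n)}$ along some sequence $T_n\to\infty$.

Consider the nonlinear solution with datum $\epsilon g$ on $[0,T]$. We use the norms of Section \ref{sec:nonlin} with $\Phi=0$ and $\sigma=7$. Let $S_k^{nl}$ be the part of \eqref{eq:volt} that is bilinear in $(\rho,h)$. Then
\[\sup_{[0,T]}|k|^{\sigma-1}|S_k^{nl}|\lesssim\jb T^{1+\beta}\sum_{l\neq0}\big(|l|^{-\sigma}+\jb{k-l}^{-\sigma}\big)D_l\int_0^TH_{k-l}\,ds\,.\]
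As long as $\epsilon+D$ is small, Lemmas \ref{lem:h} and \ref{lem:energy} give, for some $N=N(\beta)$,
\begin{gather*}
D\lesssim\jb T^N\big(\epsilon+(\epsilon+D)D\big)\,,\\
|\hat\rho_{e_1}(T)-\epsilon\rho_{lin}(T)|\lesssim\jb T^N(\epsilon+D)D\,.
\end{gather*}
If $\epsilon\jb T^{2N}$ is small, a continuity argument yields $D\lesssim\epsilon\jb T^N$. The solution then exists up to time $T$, and the last difference is $O(\epsilon^2\jb T^{3N})$. Take $T=T_n$ and $\epsilon_n=c'e^{-2\Gamma(T_n)}\jb{T_n}^{-3N}$ with $c'$ small. We obtain
\[|\hat\rho_{e_1}(T_n)|\gtrsim e^{-4\Gamma(T_n)}\jb{T_n}^{-3N}\,,\]
which is the claim in view of \eqref{eq:Gamma}.
\end{proof}

\section{Nonlinear instability}\label{sec:inst}

This section proves Theorem \ref{thm:inst} and does not use Sections \ref{sec:lin}--\ref{sec:lower}.

\subsection{Level set formulation}
Fix $\gamma'\in(\gamma,1)$ and take $\chi$ in the Gevrey class of order $1/\gamma'$. Let $\mu_*=c_R\,\chi(|v|/2R)\,\mu$, where $c_R$ normalises the mass. This function is supported in $\{|v|\leq R\}$. For $|i|\leq2$, Cauchy's estimates give
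\[|\del^j(v^i(\mu-\mu_*))|\leq C^{|j|+1}(|j|!)^{1/\gamma'}\jb v^{|i|-p}\big(\mathbf 1_{|v|\geq R/2}+|c_R-1|\big)\,.\]
Since $p\geq4$ and $M<p$, we can fix $R$ such that $\|\mu-\mu_*\|_{\mathcal X_M^{\lambda_0,\gamma}}\leq\epsilon/2$.

Let $m(w)=\int\mu_*(w,v_\perp)\,dv_\perp$. For functions of $w$, define
\[[Y]_0=\int mY\,dw\,,\qquad[Y]_1=\int m\,\del_wY\,dw=-\int m'Y\,dw\,.\]
Then $[1]_0=[w]_1=1$ and $[w]_0=[1]_1=0$. We write $x$ for $x_1$, and $\del_x^{-1}$ for the primitive with mean zero. Suppose that $V(\tau,x,w)$ is smooth and real for $|w|\leq R+1$, has mean zero in $x$, satisfies $|\del_wV|\leq\frac12$, and solves
\begin{equation}\label{eq:V}
\del_\tau V+\del_x\big(wV+\tfrac12V^2\big)=\omega^2\del_x^{-1}[V]_1\,.
\end{equation}
Define $F$ by
\begin{equation}\label{eq:level}
F\big(\tau,x,w+V(\tau,x,w),v_\perp\big)=\mu_*(w,v_\perp)\,,
\end{equation}
and by zero at all other velocities. Then $F$ is smooth and nonnegative, and $\rho=[V]_1$. Equation \eqref{eq:V} says that each graph $v_1=w+V$ is transported by the characteristics of \eqref{eq:F}. Hence $F$ solves \eqref{eq:F}. Multiplying \eqref{eq:V} by $V$ and using $\int\rho\,\del_x^{-1}\rho\,dx=0$ shows that the momentum
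\[\mathcal P=\frac12\int_\T[V^2]_1\,dx\]
is conserved.

Since $q<\frac23$, the new time
\[s=\frac{\sqrt{4\pi}}{1-3q/2}\,t^{1-3q/2}\]
tends to infinity with $t$. It satisfies $ds=\omega\,d\tau$, and $\omega=\omega_1s^d$ with $\omega_1>0$ and $d=q/(2-3q)>0$. Decompose
\[V=\omega U+Y\,,\qquad Y=w\rho+Z\,,\qquad[Z]_0=[Z]_1=0\,,\]
with $U$ and $\rho$ independent of $w$. Let $N=wY+\frac12Y^2$. For $X=(U,\rho,Z)$, equation \eqref{eq:V} is equivalent to
\begin{equation}\label{eq:X}
\del_sX=\mathcal AX-\frac ds\,(U,0,0)-\del_x\mathcal N(s,X)\,,
\end{equation}
where $\mathcal AX=(\del_x^{-1}\rho,-\del_xU,0)$ and
\[\mathcal N=\big(\tfrac12U^2,U\rho,UZ\big)+\omega^{-1}\big(\omega^{-1}[N]_0,\,[N]_1,\,N-[N]_0-w[N]_1\big)\,.\]

\subsection{Construction of the wave}
For $j=0,1$, let $\mathcal B^j$ be the space of complex triples $X=\sum_{n\neq0}X_ne^{in\theta}$ as above, with $Z_n$ holomorphic on $|w|<R+2$, for which
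\[\|X\|_{\mathcal B^j}=\sum_{n\neq0}|n|^je^{|n|}\Big(|U_n|+|\rho_n|+\sup_{|w|<R+2}|Z_n|\Big)<\infty\,.\]
Set $\mathbf c=(\cos\theta,\cos\theta,0)$ and $\mathbf s=(\sin\theta,\sin\theta,0)$.

\begin{prop}[Undamped wave]\label{prop:wave}
There is $s_0>0$ such that, for every $\eta\in(0,1]$, equation \eqref{eq:X} has a real solution on $(s_0,\infty)$ of the form
\[X=\eta\,\omega^{-\frac12}\,\tilde X\big(s,x-\Theta(s)\big)\,,\qquad\|\tilde X(s)-\mathbf c\|_{\mathcal B^1}+|\Theta'(s)-1|\lesssim s^{-d'}\,.\]
Here $d'=\min\{1,d/2\}$, and the constants do not depend on $\eta$.
\end{prop}

\begin{proof}
Let $\theta=x-\Theta$, $\Theta'=1+\varpi$ and $\mathcal L=\del_\theta+\mathcal A$. We mark the components of $\tilde X$ by tildes. Equation \eqref{eq:X} becomes
\begin{gather}
(\del_s-\mathcal L)\tilde X=\varpi\,\del_\theta\tilde X+\mathcal R(s,\tilde X)\,,\label{eq:Xt}\\
\mathcal R=\frac d{2s}\tilde X-\frac ds(\tilde U,0,0)-\eta^{-1}\omega^{\frac12}\,\del_\theta\mathcal N\big(s,\eta\omega^{-\frac12}\tilde X\big)\,.\notag
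\end{gather}
We consider it on the half-plane $\Re s>s_0$, using principal powers of $s$. The map $\mathcal R(s,\cdot):\mathcal B^1\to\mathcal B^0$ is a quadratic polynomial that depends holomorphically on $s$. On bounded sets, it is $O(|s|^{-d'})$ together with its derivative, uniformly in $\eta$.

\emph{Step 1: The linear operator.} The kernel of $\mathcal L$ is spanned by $\mathbf c$ and $\mathbf s$. Define
\[\ell_c(X)=\int_\T(U+\rho)\cos\theta\,d\theta\,,\qquad\ell_s(X)=\int_\T(U+\rho)\sin\theta\,d\theta\,,\]
and $\Pi X=X-\ell_c(X)\mathbf c-\ell_s(X)\mathbf s$. The projection $\Pi$ commutes with $\mathcal L$ and $\del_\theta$.

Let $\mathcal L_n$ be the restriction of $\mathcal L$ to the $n$-th mode of the range of $\Pi$. On the $Z$-component, $\mathcal L_n=in$. On the $(U,\rho)$-components, $\mathcal L_n=2in$ if $|n|=1$. If $|n|\geq2$, then $\mathcal L_n=in+\mathcal A_n$ on these components, with $\mathcal A_n^2=-1$ and $\|\mathcal A_n\|\leq|n|$, so that $e^{\zeta\mathcal L_n}=e^{in\zeta}(\cos\zeta+\mathcal A_n\sin\zeta)$. In all cases,
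\[\|e^{\zeta\mathcal L_n}\|\lesssim(1+|n|r)\,e^{-|n|r/2}\qquad\text{for }\zeta=i\operatorname{sgn}(n)\,r\,,\quad r\geq0\,.\]
For a bounded holomorphic function $J$ on the half-plane with values in $\Pi\mathcal B^0$, define
\[(\mathcal GJ)_n(s)=\int_0^{i\operatorname{sgn}(n)\infty}e^{\zeta\mathcal L_n}J_n(s-\zeta)\,d\zeta\,.\]
An integration by parts shows that $(\del_s-\mathcal L)\mathcal GJ=J$.

For functions on a half-plane $\Re s>s'$, let $\|\cdot\|_{j,s'}$ be the $\mathcal B^j$-norm in which each Fourier coefficient is replaced by its supremum over that half-plane. The bound on $e^{\zeta\mathcal L_n}$ has integral $O(1/|n|)$, and the rays of integration are vertical. Hence
\[\|\mathcal GJ\|_{1,s'}\lesssim\|J\|_{0,s'}\qquad\text{for all }s'\geq s_0\,.\]
The bounds on $\mathcal R$ hold in these norms too, with $|s|^{-d'}$ replaced by $(s')^{-d'}$, since they only use the convolution inequality for Fourier coefficients.

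\emph{Step 2: The fixed point.} We seek $\tilde X=A(s)\,\mathbf c+X^\perp$ with $X^\perp=(U^\perp,\rho^\perp,Z^\perp)$ in the range of $\Pi$. As $\ell_c(X^\perp)=0$, the momentum is
\[\mathcal P=\frac{\eta^2}2\Big(A^2+2\int_\T U^\perp\rho^\perp\,d\theta+\omega^{-1}\int_\T[\tilde Y^2]_1\,d\theta\Big)\,.\]
We impose the $\Pi$- and $\ell_s$-components of \eqref{eq:Xt}. In place of the $\ell_c$-component, we impose $\mathcal P=\eta^2/2$. Using $\del_\theta\mathbf c=-\mathbf s$, these conditions hold if
\begin{gather*}
X^\perp=\mathcal G\big(\varpi\,\del_\theta X^\perp+\Pi\mathcal R\big)\,,\qquad\varpi=A^{-1}\ell_s(\mathcal R)\,,\\
A=\Big(1-2\int_\T U^\perp\rho^\perp\,d\theta-\omega^{-1}\int_\T[\tilde Y^2]_1\,d\theta\Big)^{\frac12}\,.
\end{gather*}
Consider holomorphic $(X^\perp,\varpi,A)$ in the ball
\[\|X^\perp\|_{1,s_0}+\sup|\varpi|+\sup|A-1|\leq r_0\,.\]
There the right-hand sides have Lipschitz constant $O(r_0+s_0^{-d'})$, and they move the centre by $O(s_0^{-d'})$. For small $r_0$ and large $s_0$, there is a unique fixed point. The same estimates on $\Re s>s'$ show that it lies within $O((s')^{-d'})$ of the centre there. The map commutes with the reflection $\tilde X\mapsto\overline{\tilde X(\bar s,\theta,\bar w)}$, $\varpi\mapsto\overline{\varpi(\bar s)}$. By uniqueness, the fixed point is real for real arguments.

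\emph{Step 3: The remaining equation.} For real $s$, we have solved \eqref{eq:Xt} up to an additional term $\mathsf r(s)\,\mathbf c$ on the right-hand side. Equivalently, $V$ solves \eqref{eq:V} with the additional term $\eta\,\omega^{1/2}\,\mathsf r\,(\omega+w)\cos\theta$. The computation that gave conservation of momentum now yields
\[0=\frac{d\mathcal P}{d\tau}=\eta\,\omega^{\frac12}\,\mathsf r\int_\T[(\omega+w)V]_1\cos\theta\,d\theta=\eta^2\omega\,\mathsf r\,\big(A+O(\omega^{-1})\big)\,.\]
The last factor is close to one, so $\mathsf r=0$.
\end{proof}

\subsection{Back to the initial time}

\begin{proof}[Proof of Theorem \ref{thm:inst}]
Fix a large time $\tau_1>0$, independent of $\eta$, at which $s>s_0$. Proposition \ref{prop:wave} gives a solution of \eqref{eq:V} from $\tau_1$ onwards, with $|\del_wV|\lesssim\eta\omega^{-1/2}$ for $|w|\leq R+1$. We extend it to $[0,\tau_1]$. Let $\delta_1=1/(8\jb{\tau_1})$ and
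\begin{gather*}
\Omega=\{|\Re w|<R+\tfrac32,\ |\Im w|<\delta_1\}\,,\\
\|V\|_\tau=\sum_{n\neq0}e^{(\frac12-2\delta_1(\tau_1-\tau))|n|}\sup_\Omega|V_n(\tau)|\,.
\end{gather*}
Then $\|V\|_{\tau_1}\lesssim\eta$. Solutions of the Fourier truncations of \eqref{eq:V} satisfy
\[-\frac d{d\tau}\|V\|_\tau\leq\big(\|V\|_\tau-\delta_1\big)\|\del_xV\|_\tau+C\|V\|_\tau\,.\]
For small $\eta$, they therefore remain $O(\eta)$ on $[0,\tau_1]$. By Montel's theorem, a subsequence converges to the required extension. Formula \eqref{eq:level} now defines a smooth nonnegative solution of \eqref{eq:F} with mass one for all $t\geq t_0$.

At $\tau=0$, the inverse of $w\mapsto w+V$ is $v_1+O(\eta)$, holomorphically in a fixed complex neighbourhood of $\T\times[-R-1,R+1]$. Gevrey classes are stable under composition with analytic maps. Thus $F(0)-\mu_*$ has fixed compact support, is bounded in the Gevrey class of order $1/\gamma'$, and tends to zero uniformly as $\eta\to0$. The Fourier transforms of $v^j(F(0)-\mu_*)$, $|j|\leq2$, are then bounded by $Ce^{-c|k,\xi|^{\gamma'}}$ and tend to zero pointwise. By dominated convergence, $F(0)-\mu_*\to0$ in $\mathcal X_M^{\lambda_0,\gamma}$. For small $\eta$, the datum $\mathring h=F(0)-\mu$ is admissible and has norm at most $\epsilon$.

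The stated asymptotics follow from Proposition \ref{prop:wave} with $u=\omega U$, because $Y=O(\omega^{-1/2})$. Finally, $F(\tau,x,\cdot)$ is supported in $\{|v-ue_1|\leq R+1\}$ at late times. For each $R'$, the measure of $\{x:|u|\leq R'\}$ tends to zero. As $\rho$ is bounded, the mass of $F$ in any bounded set of velocities tends to zero. Hence $\|F-\mu\|_{L^1}\to2$.
\end{proof}

\appendix

\section{Slowly varying weights}\label{sec:app}

\begin{lemma}\label{lem:app}
\begin{enumerate}
\item Let $P$ be holomorphic near $\{|\Re z|\leq\theta\}$ with $|P(z)|\lesssim\jb z^d$ there. Let $\mathsf p$ be the convolution kernel of the operator $P(\del)$ with symbol $P(iy)$, and let $s\in\R$. Suppose that $|\del^j\mathsf a(\tau,r)|\lesssim e^{\theta|r|/2}$ for all $|j|$ up to a sufficiently large order depending on $s$ and $d$. Then
\[\psi\longmapsto\int\mathsf a(\tau,r)\,\mathsf p(r)\,\psi(\tau-r)\,dr\]
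is bounded from $H^{s+d}(\R)$ to $H^s(\R)$. In particular,
\[\|uP(\del)\varphi\|_{H^s}\lesssim\|u\varphi\|_{H^{s+d}}\]
if $u>0$ and sufficiently many derivatives of $\log u$ are uniformly small.
\item If $b>0$, $|(\log b)'|\leq1$ and $0\leq\varsigma\leq2$, then
\[\|\psi\|_{H^{1-\varsigma}}\lesssim\|b^{\varsigma/2}\psi\|_{H^1}+\|b^{\varsigma/2-1}\psi\|_{H^{-1}}\,.\]
\end{enumerate}
\end{lemma}

\begin{proof}
By approximation, it suffices to consider test functions. For (1), write
\[\frac{\mathsf a(\tau,r)}{\cosh(\theta r)}=\int\tilde{\mathsf a}(\tau,\zeta)\,e^{i\zeta r}\,d\zeta\,.\]
Multiplication by $\tilde{\mathsf a}(\cdot,\zeta)$ has norm $O(\jb\zeta^{-|d|-2})$ on $H^s$. Convolution with $e^{i\zeta r}\cosh(\theta r)\mathsf p(r)$ has the symbol $\frac12\sum_\pm P(\pm\theta+i(y-\zeta))$, which is $O(\jb\zeta^{|d|}\jb y^d)$. Integrating in $\zeta$ proves boundedness. The weighted estimate is the case $\mathsf a=u(\tau)/u(\tau-r)$.

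For (2), multiplication by $b^{iy}$ has norm $O(\jb y)$ on $H^{\pm1}$. Apply the three lines theorem to the $L^2$-valued function $e^{\zeta^2}\jb\del^{1-2\zeta}(b^{\varsigma/2-\zeta}\psi)$ on $0\leq\Re\zeta\leq1$, and evaluate at $\zeta=\varsigma/2$.
\end{proof}

\end{document}
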